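\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{MCorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\title{Property A for groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every countable group of birational transformations of an algebraic variety in characteristic zero has Yu's property A. This extends the theorem of Guentner, Higson, and Weinberger on linear groups to Cremona groups and to groups of polynomial automorphisms, in all dimensions. As consequences, these countable groups are exact, embed coarsely into a Hilbert space, and satisfy the Novikov conjecture.
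\end{abstract}

\maketitle

\section{Introduction}

\emph{Property A} is a non-equivariant weakening of amenability, due to Yu \cite{Yu}. For a countable group it is equivalent to having an amenable action on a compact space \cite{HR}, and to exactness of the reduced $C^*$-algebra \cite{Oz1}. It can fail even for finitely generated residually finite groups \cite{Os}, so one asks which natural families of groups have it. It is known for groups of finite asymptotic dimension \cite{HR}, linear groups \cite{GHW}, mapping class groups \cite{Ham,Ki}, and $\mathrm{Out}(F_n)$ \cite{BGH}.

The group $\Bir(X)$ of \emph{birational transformations} of a variety $X$ over a field $k$ is the group of $k$-automorphisms of its function field. The main examples are the \emph{Cremona groups} $\Bir(\mathbb P^n)$, which contain $\mathrm{GL}_n(k)$ and all polynomial automorphisms of affine $n$-space. Much work has gone into finding out which theorems on linear groups survive in this nonlinear setting. Finitely generated groups of regular automorphisms are residually finite \cite{BL}. Finitely generated groups of birational transformations of complex surfaces satisfy the Tits alternative \cite{Can}. Cremona groups are sofic \cite{Co}.

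As far as we know, property A has been open even for finitely generated subgroups of $\Bir(\mathbb P^2_\C)$ and of $\Aut(\mathbb A^3_\C)$. We settle the question in characteristic zero.

\begin{mtheorem}
Let $X$ be a geometrically irreducible variety over a field of characteristic zero. Then every countable subgroup of $\Bir(X)$ has property A.
\end{mtheorem}

\begin{MCorollary}\label{c:nov}
Let $\Gamma$ be a countable subgroup of $\Bir(X)$, with $X$ as above. Then $\Gamma$ is exact, embeds coarsely into a Hilbert space, and has split injective Baum--Connes assembly map. In particular, $\Gamma$ satisfies the Novikov conjecture.
\end{MCorollary}

\begin{MCorollary}\label{c:ring}
The automorphism group of a finitely generated field, or of a finitely generated integral domain, of characteristic zero has property A.
\end{MCorollary}

For $n\ge3$ the group $\mathrm{Out}(F_n)$ acts faithfully on the variety of $\mathrm{SL}_2$-characters of $F_n$ \cite{Ho}. So the Main Theorem also contains the theorem of Bestvina, Guirardel, and Horbez \cite{BGH} for this group. The linear case \cite{GHW} is an ingredient of our proof. Property A cannot be replaced by finite asymptotic dimension, since $\mathbb Z\wr\mathbb Z$ embeds in $\Bir(\mathbb P^1_\C)$.

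The plan of the proof comes from the work of Blufstein, Chepoi, Gui, and Osajda \cite{BCGO} on systolic complexes, which builds on a criterion of Arzhantseva, Niblo, Wright, and Zhang \cite{ANWZ}. In \cite{BCGO} a ball $B_k(x)$, with $k\le \ell$, is pushed towards a base vertex until it falls into a single interval, where it is rounded to a net. This gives nested sets $S(x,k,\ell)$ whose cardinality is bounded independently of $\ell$.

We make the same two moves with divisor classes. A group element $g$ determines a polarization $L_g$ of the function field. We push these polarizations towards the base polarization until those coming from a ball fall into at most $2^n$ very small clusters, where $n=\dim X$. Then the minimal model program rounds each class to a family of curves. The sets $S(x,k,\ell)$ become nested vector spaces $V(g,k)$ spanned by classes of curves, and the bound on cardinality becomes a bound on dimension (Lemma~\ref{l:central}).

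Several other ideas are borrowed. Divisor classes on all birational models are used as in \cite{BFJ,Can}, and inequalities between mixed degrees are central in \cite{Xie}. The dimension bound rests on deep theorems of Birkar, stated in Theorem~\ref{t:birkar}. Proposition~\ref{p:bounded} is an approximate version of his boundedness theorem for rationally connected Calabi--Yau pairs \cite{B4}, and follows the inductive pattern of \cite{BDS,B4}. Reducing property A to stabilizers goes back to \cite{DG,Oz2}, and Lemma~\ref{l:noether} adapts the union argument of \cite{BD}.

\section{Preliminaries}

\subsection{Property A}
Countable groups carry proper left-invariant metrics. A family $\mathcal X$ of subsets of a countable group has \emph{property A} if for all $R,\ep>0$ there is $S$ with the following property. Each $U\in\mathcal X$ carries probability measures $(\nu_x)_{x\in U}$ such that $\nu_x$ is supported in $B_S(x)$, and $\|\nu_x-\nu_y\|_1\le\ep$ when $d(x,y)\le R$. A cover has \emph{$\ell$-multiplicity} at most $N$ if every ball of radius $\ell$ meets at most $N$ of its elements.

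We use the following permanence properties; see \cite{DG,Gu}.
\begin{enumerate}[({A}1)]
\item For countable groups, property A passes to subgroups, extensions, finite index overgroups, and directed unions. Abelian groups and linear groups \cite{GHW} have it. The left cosets of a subgroup with property A form a family with property A.
\item For families, property A passes to subsets of members, to finite unions of families, and to unions of boundedly many members.
\item Suppose there is $N$ such that, for every $\ell$, the members of $\mathcal X$ have covers of $\ell$-multiplicity at most $N$ whose elements together form a family with property A. Then $\mathcal X$ has property A.
\item Let $G$ be a countable group with property A. Suppose that each $U\in\mathcal X$ has a map $\beta\colon U\to G$, with $d(\beta(x),\beta(y))$ bounded in terms of $d(x,y)$ alone. If for every $r$ the preimages of $r$-balls form a family with property A, then $\mathcal X$ has property A.
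\end{enumerate}

A countable subgroup of $\Bir(X)$ is defined over a countable field, which embeds in $\C$. So, by (A1), we may work over $\C$ and assume that $\Gamma\le\Bir(X)$ is finitely generated, with a word metric. We take $X$ smooth and projective of dimension $n$, and write $\K=\C(X)$.

\subsection{Divisor classes}
A \emph{model} is a smooth projective variety $Y$ with an identification $\C(Y)=\K$. A \emph{class} is an element of the direct limit, under pullback, of the real N\'eron--Severi spaces $N^1(Y)$. Nefness, bigness, pseudoeffectivity, and intersection numbers make sense for classes, and $\Bir(X)$ acts preserving them. We write $D\le D'$ if the class $D'-D$ is pseudoeffective. Intersection numbers of nef classes are monotone for this order.

For nef and big classes $D,D'$, Siu's inequality \cite[Theorem 2.2.15]{La} gives
\begin{equation}\label{e:siu}
D'\le n\,\frac{D'\cdot D^{n-1}}{D^n}\,D .
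\end{equation}
Fix a very ample divisor $L$ on $X$ and put $L_g=gL$. The \emph{degree} of $g$ is $L_g\cdot L^{n-1}$. Applying \eqref{e:siu} to the generators, we find $\Lambda_0>1$ with
\begin{equation}\label{e:lip}
L_{g'}\le\Lambda_0^{d(g,g')}L_g\qquad\text{for all }g,g'\in\Gamma .
\end{equation}

\begin{lemma}\label{l:ptolemy}
Let $n\ge2$, let $\Theta$ be a product of $n-2$ nef classes, and put $q(D,D')=D\cdot D'\cdot\Theta$. For nef classes $D_1,\dots,D_4$ we have
\[
\sqrt{q(D_1,D_2)q(D_3,D_4)}\le\sqrt{q(D_1,D_3)q(D_2,D_4)}+\sqrt{q(D_1,D_4)q(D_2,D_3)} .
\]
\end{lemma}

\begin{proof}
Call the three square roots $x,y,z$. By the Hodge index theorem the Gram matrix of the $D_i$ has at most one positive eigenvalue. This remains true when its nonnegative diagonal is replaced by zeros. The new matrix has trace zero, so its determinant is nonpositive. This determinant is $(x+y+z)(x-y-z)(x-y+z)(x+y-z)$, which would be positive if $x>y+z$.
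\end{proof}

\begin{lemma}\label{l:stable}
Let $n\ge 2$. For every $\theta>1$ there is $\kappa\in(0,1)$ such that any nef classes $c,c'$ with $c^n=c'^n=1$ and $(c+c')^n\le2^n(1+\kappa)^{3n}$ satisfy $c'\le\theta c$.
\end{lemma}

\begin{proof}
By the Khovanskii--Teissier inequalities, all numbers $c^i\cdot c'^{n-i}$ are at least $1$. Hence $u=c^{n-1}\cdot c'$ tends to $1$ as $\kappa\to0$. Let $s$ be maximal with $sc'\le c$. The Diskant inequality \cite[Theorem F]{BFJ} reads $u^{n/(n-1)}-1\ge(u^{1/(n-1)}-s)^n$. So $s\ge1/\theta$ for small $\kappa$.
\end{proof}

\subsection{Pairs and boundedness}
Divisors have rational coefficients, and $\sim$ denotes $\Q$-linear equivalence. A \emph{pair} $(W,B)$ is a normal projective variety with an effective divisor such that $K_W+B$ is $\Q$-Cartier. It is \emph{$\ep$-lc} if the log discrepancy $a(v;W,B)$ is at least $\ep$ for every divisorial valuation $v$; we always take $\ep\in(0,1]$ rational. Prime divisors are identified with their valuations.

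A \emph{fibration} is a dominant rational map $W\dashrightarrow Z$ of normal projective varieties with $\C(Z)$ algebraically closed in $\C(W)$. A birational map $Y\dashrightarrow W$ is a \emph{contraction} if every prime divisor of $W$ is a divisor of $Y$. We then write $B_W$ for the pushforward of a divisor $B$.

Given a very ample divisor $H$ on a normal variety $W$ of dimension $d$, put $\deg D=D\cdot H^{d-1}$. Then
\begin{equation}\label{e:deg}
\deg(-K_W)\le(d+1)H^d,\qquad (\deg D)H-D\sim\text{an effective divisor, for $D$ effective}.
\end{equation}
The first fact is adjunction on a general curve section. For the second, intersect $W$ with general cones over the components of $D$.

We use the following consequences of \cite{BCHM} for klt pairs. Small $\Q$-factorializations exist. Any set of exceptional divisors of log discrepancy at most $1$ can be extracted on a $\Q$-factorial variety. If $B$ is big and $K_W+B$ is pseudoeffective over a base, then there is a $\Q$-factorial minimal model over that base, on which $K+B$ is relatively semiample. Pseudoeffective thresholds of big boundaries are rational. Finally, if $Y$ is smooth, $K_Y$ is not pseudoeffective, and $c$ is ample, then the minimal model program with scaling of $c$ ends with a Mori fibre space. On its fibres $K+tc$ is numerically trivial, where $t$ is least such that $K_Y+tc$ is pseudoeffective.

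\begin{theorem}[Birkar]\label{t:birkar}
Given $d,r,\ep$, there are $r'$ and a rational $\delta\in(0,1]$ such that the following hold for every $\ep$-lc pair $(W,B)$ of dimension $d$ with $W$ $\Q$-factorial.
\begin{enumerate}[(i)]
\item Let $H$ be very ample with $H^d\le r$. Then the Cartier index of $K_W$ is at most $r'$. If $M$ is effective and $\deg B,\deg M\le r$, then $(W,B+\delta M)$ is $\ep/2$-lc.
\end{enumerate}
Now let $f\colon W\to Z$ be a morphism which is a fibration, with $K_W+B\sim f^*D$ and $B$ big over $Z$.
\begin{enumerate}[(i),start=2]
\item Suppose that $A$ is very ample on $Z$, that $A^{\dim Z}\le r$, and that $A-D$ is ample. Then $W$ has a very ample divisor $H$ such that $H^d$, $\deg f^*A$, and the Picard number $\rho(W)$ are at most $r'$. Here $Z$ may be a point, and $f$ may be birational.
\item If $\dim Z>0$, there is a $\delta$-lc pair $(Z,\Delta)$ with $D\sim K_Z+\Delta$, such that $a(v;W,B)\ge m\,a(w;Z,\Delta)$ whenever $v$ restricts to $mw$ on $\C(Z)$.
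\end{enumerate}
\end{theorem}

Part (i) is \cite[Lemma 2.24]{B1} and \cite[Theorem 1.8]{B2}, combined with \eqref{e:deg}. Part (ii) is the log boundedness of Fano type fibrations \cite{B3}, applied after adding $\frac12f^*A'$ to $B$ for a general $A'\in|2A|$. For (iii), the discriminant coefficient of $w$ in the canonical bundle formula is $1-\inf_v a(v;W,B)/m$. By \cite[Theorem 1.1]{B4} these infima are bounded below in terms of $d$ and $\ep$. The moduli part is nef and good, so it has effective representatives with arbitrarily small singularities \cite[Theorems 3.3 and 4.1]{Am}. Adding one of them to the discriminant gives $\Delta$.

We also need positivity of relative log canonical divisors.

\begin{theorem}[\cite{BP}, see also {\cite[Theorem 4.13]{Cam}}]\label{t:positive}
Let $f\colon V\to Z$ be a morphism of smooth projective varieties which is a fibration, and let $(V,\Delta)$ be klt. If $K_V+\Delta$ is $\Q$-linearly equivalent to an effective divisor on the general fibre, then $K_V+\Delta-f^*K_Z$ is pseudoeffective.
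\end{theorem}

\section{The non-uniruled case}

We begin with the case that needs no covers. The first lemma will be used again later.

\begin{lemma}\label{l:bdd}
A countable subgroup of $\Bir(X)$ whose elements have bounded degree has property A.
\end{lemma}

\begin{proof}
By \eqref{e:siu} the graphs of its elements have bounded degree. By Weil's regularization theorem the group embeds in a complex algebraic group; see \cite{HZ}. The adjoint representation of the latter has virtually abelian kernel, so (A1) applies.
\end{proof}

\begin{proposition}\label{p:nonuni}
If $X$ is not uniruled, then $\Gamma$ has property A.
\end{proposition}

\begin{proof}
By \cite{BDPP}, $K_X$ is pseudoeffective. We use the negative part $N_\sigma$ of the divisorial Zariski decomposition \cite[Chapter III]{Na}. For a model $Y$, let $\mathcal E_Y\subseteq N^1(Y)$ be spanned by the components of $N_\sigma(K_Y)$. If $Y'\to Y$ is a morphism of models, the components of $N_\sigma(K_{Y'})$ are those of $N_\sigma(K_Y)$ together with the exceptional divisors. So $N^1(Y)/\mathcal E_Y$ does not depend on $Y$, and $\Gamma$ acts linearly on this space. By (A1) and Lemma~\ref{l:bdd}, it suffices to show that the kernel has bounded degree.

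For $g$ in the kernel, the pushforward of $L_g$ to $X$ is a movable class in $L+\mathcal E_X$. If the degrees were unbounded, a rescaled limit would be a nonzero class $P\in\mathcal E_X$ in the closed movable cone. Write $P=E^+-E^-$, with $E^\pm$ effective real divisors supported on $N_\sigma(K_X)$ and without common components. The map $N_\sigma$ is subadditive, vanishes on the closed movable cone, and fixes effective divisors supported on $N_\sigma(K_X)$. Hence $E^+=N_\sigma(P+E^-)$ is at most $E^-$ coefficientwise. So $E^+=0$, and then $P=0$, a contradiction.
\end{proof}

Lemma~\ref{l:bdd} proves the Main Theorem for $n\le1$. From now on we assume that $n\ge2$ and that the Main Theorem holds in dimensions less than $n$.

\section{Covering families of bounded degree}

Let $\mathrm{Ch}$ be the Chow variety of irreducible reduced curves in $X$. The curves of $L$-degree at most $R$ form a quasi-projective part $\mathrm{Ch}_R$. A \emph{covering family} is an irreducible subvariety $T\subseteq\mathrm{Ch}$ whose members cover a dense subset of $X$.

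Let $D$ be a class on a model $Y$. The intersection number of $D$ with the strict transform of a member of $T$ is constant on a dense open subset of $T$. We denote this value by $\gamma_T(D)$. The linear form $\gamma_T$ is nonnegative on pseudoeffective classes. The group $\Bir(X)$ permutes these forms, by $(g\gamma)(D)=\gamma(g^{-1}D)$.

Let $\K_T$ be the field of functions that are constant on the general member of $T$. It is a proper subfield of $\K$, algebraically closed in $\K$. It depends only on $\gamma_T$, because $f\in\K_T$ if and only if $\gamma_T(f^*\mathcal O_{\mathbb P^1}(1))=0$.

The next lemma is a version of the differentiation argument of \cite{EKL}.

\begin{lemma}\label{l:chain}
If $\K_T=\C$, there is $m$ such that $D^n\le(m\gamma_T(D))^n$ for every base point free divisor $D$ on a model.
\end{lemma}

\begin{proof}
The rational quotient of $X$ by $T$ is a point \cite[Section IV.4]{Ko}. So for some $m$ there is an irreducible variety of chains $x_0,C_1,x_1,\dots,C_m,x_m$ with the following properties. For a general chain, $C_j$ is a general member of $T$, the points $x_{j-1},x_j$ are general on $C_j$, and $(x_m,x_0)$ is general in $X\times X$. Let $W_j$ be the closure of the set of pairs $(x_j,x_0)$. Then $W_0$ is the diagonal, $W_m=X\times X$, and each $W_j$ dominates both factors.

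Take $D$ effective, and put $E=H^0(kD)\subset\K$ and $e=k\gamma_T(D)$. Suppose that $\dim E>\binom{me+n}{n}$. Then some nonzero function $\sigma(x,y)\in E\otimes_\C\K$ vanishes to order greater than $me$ along $W_0$. We claim that its order along $W_j$ is greater than $(m-j)e$.

Assume this for $j-1$. A derivative $\sigma'$ of $\sigma$ in the variable $y$, of order at most $(m-j)e$, lies in $E\otimes\K$. It vanishes to order greater than $e$ along $W_{j-1}$. For a general chain, $\sigma'(\cdot,x_0)$ has at most $e$ poles on $C_j$, counted with multiplicity, so it vanishes on $C_j$. Thus all these derivatives vanish on $W_j$. Since $W_j$ dominates the first factor, the $y$-directions span its normal space at a general point. The claim follows.

For $j=m$ we get $\sigma=0$, a contradiction. So $\dim E\le\binom{me+n}{n}$, and we let $k\to\infty$.
\end{proof}

\begin{lemma}\label{l:stab}
For every covering family $T$, the stabilizer $\Gamma_T$ of $\gamma_T$ in $\Gamma$ has property A.
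\end{lemma}

\begin{proof}
If $\K_T=\C$, then Lemma~\ref{l:chain} gives $(L+L_g)^n\le(2m\gamma_T(L))^n$ for $g\in\Gamma_T$. So Lemma~\ref{l:bdd} applies.

Otherwise $\Gamma_T$ preserves $\K_T$, whose transcendence degree lies strictly between $0$ and $n$. The image of $\Gamma_T$ in $\Aut(\K_T/\C)$ has property A by induction. So does the kernel, which acts birationally on the generic fibre, a geometrically irreducible variety over $\K_T$. We conclude by (A1).
\end{proof}

\begin{lemma}\label{l:noether}
Fix $R$. The sets $\{g\in\Gamma:\gamma(L_g)\le R\}$, where $\gamma$ runs over the forms of all covering families, form a family with property A.
\end{lemma}

\begin{proof}
For a closed subset $T\subseteq\mathrm{Ch}_R$, let $U(\gamma,T)$ be the set of $g$ such that $g^{-1}\gamma=\gamma_{T'}$ for some covering family $T'\subseteq T$. We show by Noetherian induction on $T$ that the family $\{U(\gamma,T)\}_\gamma$ has property A. The case $T=\mathrm{Ch}_R$ is the lemma. By (A2) we may assume that $T$ is irreducible. We may also assume that $T$ is a covering family, since otherwise the sets are empty.

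Fix $\ell$. For each $h\in B_{2\ell}(1)\setminus\Gamma_T$ choose a class $D_h$ with $\gamma_T(hD_h)\ne\gamma_T(D_h)$. Let $T^\circ\subseteq T$ be a dense open set on which the finitely many classes $D_h$ and $hD_h$ have their generic degrees. Put $P=U(\gamma,T)\setminus U(\gamma,T\setminus T^\circ)$. For $g\in P$, the form $g^{-1}\gamma$ agrees with $\gamma_T$ on all these classes. If $g,gh\in P$ with $h\in B_{2\ell}(1)\setminus\Gamma_T$, then
\[
\gamma_T(D_h)=((gh)^{-1}\gamma)(D_h)=(g^{-1}\gamma)(hD_h)=\gamma_T(hD_h),
\]
which is false. So the points of $P$ in a ball of radius $\ell$ lie in one left coset of $\Gamma_T$.

Cover $U(\gamma,T)$ by $U(\gamma,T\setminus T^\circ)$ and the intersections of $P$ with these cosets. This cover has $\ell$-multiplicity at most $2$. By induction and Lemma~\ref{l:stab}, we can apply (A3).
\end{proof}

\section{Extremal families}

The goal of this section is the following bound. It plays the role of the bound on nets in intervals in \cite{BCGO}. Let $Y$ be smooth and projective, and let $C$ be the general member of a covering family of curves on $Y$. We call $C$ \emph{extremal} if there is a nef and big divisor $B_C$ such that $K_Y+B_C$ is pseudoeffective and $(K_Y+B_C)\cdot C=0$.

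\begin{theorem}\label{t:rank}
For every $n$ there are $\eta_n>0$ and $N_n$ with the following property. Let $Y$ be smooth and projective of dimension at most $n$, and let $B$ be a nef and big divisor with $K_Y+B$ pseudoeffective. If $C_1,\dots,C_s$ are extremal and $(K_Y+B)\cdot C_i\le\eta_n$ for all $i$, then their numerical classes span a space of dimension at most $N_n$.
\end{theorem}

We will prove it by contracting $Y$ to a variety in a bounded family. This requires a notion of degree that descends along fibrations.

\begin{definition}
A \emph{weight} on a normal projective variety $Y$ is a linear form $\alpha$ on Weil divisors that is nonnegative on effective divisors and zero on principal ones.

A fibration $f\colon Y\dashrightarrow Z$ is \emph{admissible} if $\dim Z>0$ and every prime divisor of $Y$ dominates either $Z$ or a prime divisor of $Z$. Then every Weil divisor $D$ on $Z$ has a pullback $f^\sharp D$, computed at the generic points of the prime divisors of $Y$.

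The weight $\alpha$ is \emph{steep} if $\alpha(f^\sharp K_Z)\le-1$ for every admissible $f$.
\end{definition}

The identity is admissible, so a steep weight has $\alpha(K_Y)\le-1$. Admissible fibrations are closed under composition, and their pullbacks compose. Hence, if $\alpha$ is steep and $f$ is admissible, $\alpha\circ f^\sharp$ is a steep weight on $Z$.

Any fibration with positive-dimensional base becomes admissible after blowing up the base. Indeed, only finitely many prime divisors of $Y$ have image of codimension at least two. They restrict to multiples of divisorial valuations of $\C(Z)$, and it suffices to extract these.

\begin{lemma}\label{l:ample}
Given $d,r,\ep$, there is $\tau>0$ with the following property. Let $(W,B)$ be a $\Q$-factorial $\ep$-lc pair of dimension $d$, and let $H$ be very ample with $H^d\le r$. If $D=K_W+B$ is equivalent to an effective divisor and $\deg D\le\tau$, then $H-D$ is ample.
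\end{lemma}

\begin{proof}
Take $\tau\le1$ rational. By \eqref{e:deg}, $\deg B\le1+(d+1)r$, and there is an effective $M\sim H-D/\tau$. It has degree at most $r$. By Theorem~\ref{t:birkar}(i), the pair $(W,B+\delta M)$ is klt for some $\delta$ independent of $\tau$. By the bound on lengths of extremal rays,
\[
K_W+B+\delta M+2dH\sim(2d+\delta)H-(\delta/\tau-1)D
\]
is nef. Choose $\tau$ with $\delta/\tau-1>2d+\delta$.
\end{proof}

\begin{proposition}\label{p:bounded}
Given $d\ge1$ and $\ep$, there are positive $\eta_0,\ep',r$ with the following property. Let $(Y,B)$ be an $\ep$-lc pair of dimension $d$ with $K_Y+B$ pseudoeffective. Suppose that $\alpha(K_Y+B)<\eta\le\eta_0$ for some steep weight $\alpha$. Then there are a contraction $Y\dashrightarrow W$, with $W$ $\Q$-factorial, and a very ample divisor $H$ on $W$, such that
\[
H^d\le r,\qquad (W,B_W)\text{ is $\ep'$-lc},\qquad \deg(K_W+B_W)\le r\eta .
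\]
\end{proposition}

\begin{proof}
We argue by induction on $d$. All constants depend only on $d$ and $\ep$, and we decrease $\eta_0\le1/2$ as needed. Pass to a small $\Q$-factorialization and add a small general ample divisor to $B$. We may thus assume that $Y$ is $\Q$-factorial, $B$ is big, and $(Y,B)$ is $\ep/2$-lc. The conclusion for the larger boundary implies the one for the original boundary.

\medskip\noindent\emph{Step 1: a fibration.}
Let $\lambda\le1$ be least such that $K_Y+\lambda B$ is pseudoeffective. Then $\lambda\alpha(B)\ge-\alpha(K_Y)\ge1$ and $(1-\lambda)\alpha(B)\le\alpha(K_Y+B)$. Hence
\begin{equation}\label{e:lambda}
1-\lambda<\eta .
\end{equation}
The divisor $K_Y+\lambda B$ is not big. So its minimal model gives a fibration $Y\dashrightarrow Z$ with $\dim Z<d$. If $\dim Z>0$, we blow up $Z$ to make the fibration admissible.

Let $\pi\colon Y'\to Y$ be a log resolution with a morphism to $Z$. Let $B'$ be the strict transform of $\lambda B$ plus $1-\ep/4$ times the reduced exceptional divisor. Then $(Y',B')$ is $\ep/4$-lc, $B'$ is big, and
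\begin{equation}\label{e:exc}
K_{Y'}+B'=\pi^*(K_Y+\lambda B)+\sum_{E\text{ exceptional}}e_EE,\qquad e_E\ge\ep/4 .
\end{equation}
Let $(Y_1,B_1)$ be a minimal model of $(Y',B')$ over $Z$, and let $Y_1\to Z_1\to Z$ be its relative ample model. On the generic fibre over $Z$, the divisor $K_{Y'}+B'$ has Iitaka dimension zero. So $Z_1\to Z$ is birational.

If $Z$ is a point, put $W=Y_1$, $T=Z$, and $D=0$, and go to Step 4. This always happens when $d=1$.

\medskip\noindent\emph{Step 2: bounding the base.}
By Theorem~\ref{t:birkar}(iii), $K_{Y_1}+B_1$ is equivalent to the pullback of $K_{Z_1}+\Delta$, for a $\delta$-lc pair $(Z_1,\Delta)$. The divisor $K_Y+\lambda B$ is equivalent to an effective one. By \eqref{e:exc}, so are $K_{Y_1}+B_1$ and $K_{Z_1}+\Delta$.

The fibration $f\colon Y\dashrightarrow Z_1$ is admissible. On a common resolution, the pullback of $K_{Y'}+B'$ exceeds that of $K_{Y_1}+B_1$ by an effective divisor. Pushing forward to $Y$ gives
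\[
\alpha\big(f^\sharp(K_{Z_1}+\Delta)\big)\le\alpha(K_Y+\lambda B)<\eta .
\]
By induction there are a contraction $Z_1\dashrightarrow T$, with $T$ $\Q$-factorial, and a very ample $A$ with $A^{\dim T}\le r_1$. Moreover $(T,\Delta_T)$ is $\delta'$-lc, and $D=K_T+\Delta_T$ has degree at most $r_1\eta$. By Lemma~\ref{l:ample}, $A-D$ is ample.

\medskip\noindent\emph{Step 3: a model over $T$.}
Let $V$ be a resolution of $Y_1$ with a morphism to a common resolution of $Z_1$ and $T$. Write $\phi\colon V\to T$ for the induced map. With compatible canonical divisors, define $B^\flat$ by
\[
K_V+B^\flat=(K_{Y_1}+B_1)_V-(K_{Z_1}+\Delta)_V+(K_T+\Delta_T)_V ,
\]
where the subscript $V$ denotes pullback. Then $K_V+B^\flat\sim\phi^*D$.

Let $v$ be a prime divisor of $V$, with coefficient $b_v$ in $B^\flat$. If $v$ dominates $T$, then $1-b_v=a(v;Y_1,B_1)\ge\ep/4$. If $v$ restricts to $mw$ on $\C(T)$, then Theorem~\ref{t:birkar}(iii) gives
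\[
1-b_v=a(v;Y_1,B_1)-m\,a(w;Z_1,\Delta)+m\,a(w;T,\Delta_T)\ge\delta' .
\]
Fix a rational number $\ep_1$ with $0<\ep_1<\min\{\ep/4,\delta'\}$.

Call $v$ \emph{good} if it is a divisor of $Y_1$ whose image in $T$ has codimension at most one. Otherwise call it \emph{bad}. There are finitely many bad divisors. Since $Z_1\dashrightarrow T$ is a contraction, good divisors have the same coefficients in $B^\flat$ as in $B_1$. Let $B^+$ be obtained from $B^\flat$ by raising the coefficient of each bad divisor to $1-\ep_1$. For $V$ sufficiently high, $B^+$ has simple normal crossings. Then $(V,B^+)$ is $\ep_1$-lc, and $B^+$ is big over $T$. The effective divisor $E=B^+-B^\flat$ is supported on exactly the bad divisors, and $K_V+B^+\sim\phi^*D+E$.

We claim that $\phi_*\mathcal O_V(kE)=\mathcal O_T$ whenever $kE$ is integral and $k>0$. A local section has no poles on the generic fibre of $Y_1\to Z_1$, so it lies in $\C(T)$. Every prime divisor $w$ of $T$ is a divisor of $Z_1$, and hence is dominated by a good divisor. So the section has no pole along $w$. This proves the claim.

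Let $W$ be a minimal model of $(V,B^+)$ over $T$. The divisor $E_W$ is semiample over $T$, and the claim forces $E_W=0$. So all divisors of $W$ are good.

\medskip\noindent\emph{Step 4: conclusion.}
In all cases we have a contraction $Y'\dashrightarrow W$ and a morphism $\phi\colon W\to T$. The pair $(W,B'_W)$ is $\ep_1$-lc (with $\ep_1=\ep/4$ if $T$ is a point), $B'_W$ is big, and $K_W+B'_W\sim\phi^*D$. Theorem~\ref{t:birkar}(ii) gives a very ample $H$ on $W$ with $H^d\le r_2$.

If $\dim T>0$, then $\deg\phi^*A\le r_2$, and $r_1\eta A-D$ is pseudoeffective by \eqref{e:deg}. So in all cases $\deg(K_W+B'_W)\le r_3\eta$. By \eqref{e:exc}, this degree would be at least $\ep/4$ if a $\pi$-exceptional divisor survived on $W$. For small $\eta_0$ none survives. Thus $Y\dashrightarrow W$ is a contraction and $B'_W=\lambda B_W$.

Since $\lambda\ge1/2$, \eqref{e:deg} gives $\deg B_W\le r_4$. By \eqref{e:lambda}, $\deg(K_W+B_W)\le(r_3+r_4)\eta$. Finally, by \eqref{e:lambda} and Theorem~\ref{t:birkar}(i), the pair $(W,B_W)$ is $\ep_1/2$-lc when $\eta_0$ is small.
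\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rank}]
We argue by induction on $n$, so we may assume $\dim Y=n$. Let $\K_i\subset\C(Y)$ consist of the functions whose divisor of poles has intersection number zero with $C_i$. This is a proper subfield, algebraically closed in $\C(Y)$. Put $\K_0=\bigcap_i\K_i$.

\medskip\noindent\emph{Case 1: $\K_0\ne\C$.}
Generators of $\K_0$ define a rational map on $Y$ that is regular near each general $C_i$ and constant on it. Resolve this map without changing $Y$ where it is regular. A very general fibre $F$ is smooth, irreducible, and of dimension less than $n$. It is covered by members of each of the families. The hypotheses restrict to $F$, and the classes of the $C_i$ on $Y$ are images of their classes on $F$. We conclude by induction.

\medskip\noindent\emph{Case 2: $\K_0=\C$.}
Transcendence degrees drop along a decreasing chain of relatively algebraically closed subfields. So $\bigcap_{i\in I}\K_i=\C$ for a set $I$ of at most $n$ indices. We claim that the weight $\alpha(D)=\sum_{i\in I}D\cdot C_i$ is steep.

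Let $f\colon Y\dashrightarrow Z$ be admissible. Resolving $Z$ does not change $f^\sharp K_Z$, so assume that $Z$ is smooth, and let $A$ be very ample on $Z$. Let $\pi\colon V\to Y$ be a resolution on which $f$ becomes a morphism $f_V$. Since $B_{C_i}$ is nef and big, we can write $\pi^*B_{C_i}\sim\Delta+tf_V^*A$ with $t>0$ and $(V,\Delta)$ klt. By \cite{BCHM}, $K_Y+B_{C_i}$ is equivalent to an effective divisor, so Theorem~\ref{t:positive} applies to $(V,\Delta)$. Pushing forward to $Y$ and intersecting with $C_i$, we get
\[
f^\sharp K_Z\cdot C_i\le(K_Y+B_{C_i}-tf^\sharp A)\cdot C_i=-t\,f^\sharp A\cdot C_i\le0 .
\]
If $f^\sharp A\cdot C_i=0$, then $\C(Z)\subseteq\K_i$. This cannot hold for all $i\in I$. So the integer $\alpha(f^\sharp K_Z)$ is negative, as claimed.

Replace $B$ by an equivalent effective divisor with $(Y,B)$ $\frac12$-lc, and choose an effective $G\sim K_Y+B$. We have $\alpha(K_Y+B)<2n\eta_n$. For small $\eta_n$, Proposition~\ref{p:bounded} gives a contraction $Y\dashrightarrow W$ and a very ample $H$, with constants depending only on $n$. By \eqref{e:deg}, $\deg B_W$ is bounded. By Theorem~\ref{t:birkar}(i), the index of $K_W$ is at most some $r'$, and $(W,(1+\delta)B_W)$ is $\ep'/2$-lc. Here $r'$ and $\delta$ depend only on $n$, and we require $\eta_n\le\delta/(2r')$.

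Let $\mathcal E$ be the set of prime divisors of $Y$ that are contracted on $W$ and have nonzero intersection with some $C_i$. The space $N^1(Y)$ is spanned by the pullback of $N^1(W)$ and the contracted divisors. So the span of the $C_i$ has dimension at most $\rho(W)+|\mathcal E|$. It remains to bound this number.

Let $E\in\mathcal E$, say $E\cdot C_i\ge1$. Then $\ord_EG\le G\cdot C_i\le\eta_n$. Since $K_Y+B-G\sim0$, we have
\[
a(E;W,B_W)+\ord_EG_W=1-\ord_EB+\ord_EG .
\]
So $a:=a(E;W,B_W)$ is at most $1+\eta_n$. The number $a_0=a(E;W,0)\ge a$ is either at most $1$ or at least $1+1/r'$. In both cases
\[
a\big(E;W,(1+\delta)B_W\big)=a-\delta(a_0-a)\le1 .
\]
Therefore we can extract $\mathcal E$ by a morphism $W'\to W$ with $W'$ $\Q$-factorial. The pullback of $D=K_W+(1+\delta)B_W$ defines an $\ep'/2$-lc pair on $W'$.

Write $D=(1+\delta)(K_W+B_W)-\delta K_W$. For small $\eta_n$, the divisor $H-(K_W+B_W)$ is ample by Lemma~\ref{l:ample}. Also $K_W+2nH$ is nef. Hence $(2n+2)H-D$ is ample. Now Theorem~\ref{t:birkar}(ii), applied to $W'\to W$, bounds $\rho(W')=\rho(W)+|\mathcal E|$ in terms of $n$.
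\end{proof}

\section{The uniruled case}

In this section $X$ is uniruled, so no model has pseudoeffective canonical class. We first push the polarizations $L_g$ towards $L$. This is done dually, on linear forms.

\begin{lemma}\label{l:flow}
Let $\ell\ge1$ and $\kappa>0$. There are a constant $M$, a partition of $\Gamma$, and linear forms $h_g$, $g\in\Gamma$, on the space of classes, such that:
\begin{enumerate}[(a)]
\item $h_g(L_g)\le M$, and $D\cdot L_g^{n-1}\le Mh_g(D)$ for all nef $D$;
\item the partition has $\ell$-multiplicity at most $2^n$;
\item if $g,g'$ lie in the same part and $d(g,g')\le2\ell$, then $h_{g'}(D)\le(1+\kappa)h_g(D)$ for all nef $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda=\Lambda_0^{2\ell}$ and $Q=2\Lambda^{2n}$. For $0\le p\le n-1$ define
\[
\mu_p(g)=\frac{L^{p+1}\cdot L_g^{n-p-1}}{L^p\cdot L_g^{n-p}},\qquad
u_p^g(D)=\frac{D\cdot L^p\cdot L_g^{n-p-1}}{L^{p+1}\cdot L_g^{n-p-1}} .
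\]
Let $m_p(g)$ be the largest integer power of $Q$ not exceeding $\mu_p(g)$. Partition $\Gamma$ according to the value of $(m_0,\dots,m_{n-1})$. For a large $w\ge1$, to be chosen, set
\[
h_g=\sum_{p=0}^{n-1}w^p\,m_p(g)\,u_p^g .
\]
We have $u^g_p(L_g)=1/\mu_p(g)$, so $h_g(L_g)\le nw^n$. The term $p=0$ shows that $h_g(D)\ge D\cdot L_g^{n-1}/(QL^n)$ for nef $D$. This gives (a). By \eqref{e:lip}, each $\mu_p$ varies by a factor less than $Q$ on a ball of radius $\ell$. So each $m_p$ takes at most two values there, which gives (b).

For (c), fix a nef class $D$ and $p\le n-2$. We replace $L_g$ by $L_{g'}$ in $u_p^g(D)$, one factor at a time. Let $\Theta=L^p\cdot L_g^{i}\cdot L_{g'}^{j}$ with $p+i+j=n-2$, and let $q$ be the associated form. Lemma~\ref{l:ptolemy} gives
\[
\sqrt{\frac{q(D,L_{g'})}{q(L,L_{g'})}}\le\sqrt{\frac{q(D,L_g)}{q(L,L_g)}}
+\sqrt{\frac{q(D,L)\,q(L_g,L_{g'})}{q(L,L_g)\,q(L,L_{g'})}} .
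\]
Replacing every $L_{g'}$ by $L_g$ in the last fraction changes it by a factor of at most $\Lambda^{4n}$. The result is $u_{p+1}^g(D)\mu_{p+1}(g)/\mu_p(g)$. Summing over $j$, we obtain
\[
\sqrt{u_p^{g'}(D)}\le\sqrt{u_p^g(D)}+n\Lambda^{2n}\sqrt{\frac{\mu_{p+1}(g)}{\mu_p(g)}\,u_{p+1}^g(D)} .
\]
For $p=n-1$ we simply have $u_p^{g'}=u_p^g$.

Multiply the $p$-th inequality by $\sqrt{w^pm_p}$, where $m_p=m_p(g)=m_p(g')$. Note that $m_p\,\mu_{p+1}(g)/\mu_p(g)\le Qm_{p+1}$. The triangle inequality in Euclidean $n$-space now gives
\[
\sqrt{h_{g'}(D)}\le\Big(1+n\Lambda^{2n}\sqrt{Q/w}\Big)\sqrt{h_g(D)} .
\]
So (c) holds for large $w$.
\end{proof}

The next lemma is the heart of the proof. It is our counterpart of the construction of the sets $S(x,k,\ell)$ in \cite{BCGO}. Put $N=2^nN_n$, with $N_n$ from Theorem~\ref{t:rank}.

\begin{lemma}\label{l:central}
For every $\ell\ge1$ there are $R$ and forms $\gamma_g$, $g\in\Gamma$, of covering families, satisfying:
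\begin{enumerate}[(a)]
\item $\gamma_g(L_g)\le R$ for all $g$;
\item for all $g$, the $\Q$-span of $\{\gamma_{g'}:g'\in B_\ell(g)\}$ has dimension at most $N$;
\item for every $s$ there is a finite set $\Sigma_s\subset\Q$ with the following property. Let $g_1,\dots,g_q\in B_s(g_0)$, where $q\le N$ and $\gamma_{g_1},\dots,\gamma_{g_q}$ are linearly independent. If $\gamma_{g_0}=\sum_{i=1}^q a_i\gamma_{g_i}$, then all $a_i$ lie in $\Sigma_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Terminal Fano varieties $\Phi$ of dimension at most $n$ form a bounded family \cite{B2}. So there are $I$ and $J$, depending only on $n$, such that $-IK_\Phi$ is very ample and a general curve section $C$ of $\Phi$ in this embedding has $-K_\Phi\cdot C\le J$. Choose $\theta>1$ with $(\theta^2-1)J\le\eta_n$. Take $\kappa$ from Lemma~\ref{l:stable}, and apply Lemma~\ref{l:flow}.

We first define the forms $\gamma_g$. Let $e_g$ be the infimum of $h_g(c)$ over nef classes $c$ with $c^n=1$. By Lemma~\ref{l:flow}(a) and the Khovanskii--Teissier inequalities, $1/M\le e_g\le M$. Choose a class $c_g$ with
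\[
c_g^n=1,\qquad h_g(c_g)\le(1+\kappa)e_g ,
\]
which is a positive multiple of an ample divisor on some model $Y_g$. Let $t_g>0$ be least such that $K_{Y_g}+t_gc_g$ is pseudoeffective. This threshold does not change on higher models, and the class $B_g=t_gc_g$ is rational.

Run the minimal model program on $Y_g$ with scaling of $c_g$. It gives a contraction $Y_g\dashrightarrow X_g$ and a Mori fibre space $X_g\to Z_g$, whose general fibre is a terminal Fano variety. The curve sections $C_g$ of the general fibres, as above, give a covering family. Let $\gamma_g$ be its form.

A general $C_g$ avoids any given closed subset of $X_g$ of codimension two. So, on every model $Y$ dominating $Y_g$, it lies in the locus where $Y\dashrightarrow X_g$ is an isomorphism. Hence
\begin{equation}\label{e:curve}
(K_Y+B_g)\cdot C_g=0,\qquad 0<-K_Y\cdot C_g\le J .
\end{equation}
In particular $C_g$ is extremal on $Y$. Moreover, $\gamma_g$ vanishes on divisors exceptional over $Y$. So linear relations among finitely many of the $\gamma_g$ can be read off on any model dominating the corresponding $Y_g$.

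We now prove (a); the constants $R_1,R_2$ below do not depend on $g$. We have $c_g\cdot L_g^{n-1}\le2M^2$, so $c_g\le R_1L_g$ by \eqref{e:siu}. Then $L_g\cdot c_g^{n-1}\le R_1^{n-1}L^n$, so $L_g\le R_2c_g$ by \eqref{e:siu} again. Let $t_0>0$ be the pseudoeffective threshold of $L$. It is also that of $L_g$, and therefore $t_g\ge t_0/R_1$. By \eqref{e:curve},
\[
\gamma_g(L_g)\le R_2\gamma_g(c_g)\le R_2J/t_g\le R_1R_2J/t_0=:R .
\]

For (b), let $g',g''\in B_\ell(g)$ lie in the same part of the partition. By Lemma~\ref{l:flow}(c),
\[
h_{g'}(c_{g''})\le(1+\kappa)^2e_{g''}\le(1+\kappa)^3e_{g'} .
\]
By the definition of $e_{g'}$, it follows that $(c_{g'}+c_{g''})^n\le2^n(1+\kappa)^{3n}$. Lemma~\ref{l:stable} gives $c_{g'}\le\theta c_{g''}$ and $c_{g''}\le\theta c_{g'}$. Hence $t_{g'}\le\theta t_{g''}$ and $B_{g'}\le\theta^2B_{g''}$.

Let $Y$ dominate the models attached to all elements of the finite set $B_\ell(g)$. By \eqref{e:curve},
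\[
(K_Y+B_{g'})\cdot C_{g''}\le(\theta^2-1)\,B_{g''}\cdot C_{g''}\le(\theta^2-1)J\le\eta_n .
\]
Fix $g'$ and let $g''$ vary. By Theorem~\ref{t:rank}, the forms coming from one part span a space of dimension at most $N_n$. The ball meets at most $2^n$ parts, so (b) holds.

For (c), fix very ample divisors $A_1,\dots,A_\rho$ spanning $N^1(X)$. Choose $b$ such that $bL+K_X$ and all $bL-A_j$ are ample. Let $Y$ dominate the model $g_0X$ and all $Y_{g_i}$. The space $N^1(Y)$ is spanned by the classes $g_0A_j$ and the divisors $E$ exceptional over $g_0X$.

By (a) and \eqref{e:lip}, $\gamma_{g_i}(L_{g_0})\le\Lambda_0^sR$. Hence $\gamma_{g_i}(g_0A_j)\le b\Lambda_0^sR$. Every $E$ has coefficient at least $1$ in $K_Y-g_0K_X$, and $\gamma_{g_i}(K_Y)<0$. So
\[
\gamma_{g_i}(E)\le-\gamma_{g_i}(g_0K_X)\le b\Lambda_0^sR .
\]
Thus the $\gamma_{g_i}$ are represented by integer vectors with entries in $[0,b\Lambda_0^sR]$. By Cramer's rule, each $a_i$ is a quotient of two determinants of size at most $N$ with such entries. This proves (c).
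\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition~\ref{p:nonuni} we may assume that $X$ is uniruled. We verify (A3) with the constant $N$. Fix $\ell$ and apply Lemma~\ref{l:central} with $2N\ell$ in place of $\ell$. For $0\le k\le2N\ell$ put
\[
V(g,k)=\operatorname{span}_\Q\{\gamma_{g'}:g'\in B_k(g)\} .
\]
These spaces increase with $k$ and have dimensions between $1$ and $N$. Also $V(g',k)\subseteq V(g,k+d(g,g'))$ whenever both sides are defined.

For each $g$ choose $j=j(g)\in\{0,\dots,N-1\}$ with $V(g,2j\ell)=V(g,(2j+2)\ell)$, and call this space $V(g)$. If $g'\in B_\ell(g)$ and $j=j(g')$, then
\[
V(g')=V(g',2j\ell)\subseteq V(g,(2j+1)\ell)\subseteq V(g',(2j+2)\ell)=V(g') .
\]
So $V(\cdot)$ takes at most $N$ values on $B_\ell(g)$. In other words, the sets $U_V=\{g:V(g)=V\}$ form a cover of $\Gamma$ of $\ell$-multiplicity at most $N$.

It remains to show that the family $\{U_V\}$ has property A. By (A2) we may fix $q=\dim V$. Identify each $V$ with $\Q^q$. For $g\in U_V$, choose an ordered basis of $V$ among the forms $\gamma_{g'}$ with $g'\in B_{2N\ell}(g)$, whose first vector is $\gamma_g$. These vectors are the columns of a matrix $\beta(g)\in\mathrm{GL}_q(\Q)$.

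Let $g,g'\in U_V$. By Lemma~\ref{l:central}(c), the entries of $\beta(g)^{-1}\beta(g')$ lie in $\Sigma_s$ for $s=d(g,g')+4N\ell$. So $d(\beta(g),\beta(g'))$ is bounded in terms of $d(g,g')$, independently of $V$.

The preimage of an $r$-ball under $\beta$ is a union of boundedly many fibres of $\beta$. On a fibre, $\gamma_g$ has a constant value $\gamma$. By Lemma~\ref{l:central}(a), the fibre lies in $\{g:\gamma(L_g)\le R\}$. By Lemma~\ref{l:noether} and (A2), the preimages of $r$-balls form a family with property A. Since $\mathrm{GL}_q(\Q)$ has property A, so does $\{U_V\}$, by (A4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:nov}]
For a countable group, property A implies exactness \cite{HR,Oz1}, coarse embeddability into a Hilbert space \cite{Yu}, and split injectivity of the assembly map \cite{Hi}. The last property implies the Novikov conjecture.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ring}]
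Passing to the fraction field, it suffices to treat a finitely generated field $F$. The group $\Aut(F)$ is countable. The algebraic closure $k$ of $\Q$ in $F$ is a number field, so $\Aut(F/k)$ has finite index in $\Aut(F)$. Since $F$ is the function field of a geometrically irreducible variety over $k$, the Main Theorem applies.
\end{proof}

\section{Final remarks and open questions}

Characteristic zero enters our proof through resolution of singularities, the minimal model program, Theorems~\ref{t:birkar} and~\ref{t:positive}, and Lemma~\ref{l:chain}. The theorem of \cite{GHW} holds over every field.

\begin{question}
Does the Main Theorem hold in positive characteristic?
\end{question}

Countable linear groups have finite decomposition complexity \cite{GTY}, which implies property A. We do not obtain this stronger conclusion: our covers have multiplicity $N$ rather than $2$, and their elements are unbounded.

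\begin{question}
Do countable subgroups of $\Bir(X)$ have finite decomposition complexity?
\end{question}

Finally, free abelian subgroups of unbounded rank force infinite asymptotic dimension. We do not know whether this is the only obstruction here.

\begin{question}
Let $\Gamma\le\Bir(\mathbb P^n_\C)$ be finitely generated, with a bound on the ranks of its free abelian subgroups. Does $\Gamma$ have finite asymptotic dimension?
\end{question}

\end{document}
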